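# Gluing methods for multi-solitons and vortex dynamics in the generalized SQG equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, compactly supported solutions of the generalized surface quasi-geostrophic equation that exist for all large times and are not steady in any moving frame. They converge in every Sobolev norm either to a sum of travelling waves with arbitrary distinct velocities, or to a self-similar expanding system of vortices. We also show that every collisionless point vortex motion on a bounded time interval is a limit of smooth solutions. The results hold for all $0<s\le 1$, which includes the SQG and Euler equations.

## 1. Introduction

We study the active scalar equation
$$\omega_t+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad \psi=(-\Delta)^{-s}\omega=G*\omega\qquad\text{in }\mathbb R^2\simeq\mathbb C. \tag{1.1}$$
Here $0<s\le1$, $(a,b)^\perp=(b,-a)$, and
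$$\nabla G(x)=-\gamma_s\frac{x}{|x|^p},\qquad \gamma_s>0,\qquad p:=4-2s\in[2,4).$$
The case $s=1$ is Euler's equation, and $s=\frac12$ is the surface quasi-geostrophic (SQG) equation [8]. Formally, a sum of Dirac masses $\sum_j\kappa_j\delta(x-\xi_j(t))$ with $\kappa_j\neq0$ solves (1.1) when
$$\dot\xi_j=V_j(\xi):=\sum_{k\ne j}\kappa_k\nabla^\perp G(\xi_j-\xi_k),\qquad j=1,\dots,N. \tag{1.2}$$

For $s=1$, Marchioro and Pulvirenti [23] proved that collisionless solutions of (1.2) are limits of regular flows. Dávila, del Pino, Musso and Wei [12] described the cores of such flows by a gluing method. Some Euler flows made of several vortices are also known for all positive times. Dávila, del Pino, Musso and Parmeshwar glued two symmetric vortex pairs travelling in opposite directions [10], and three expanding vortices [11]. See also Zbarsky [30] for expanding patches, and [1] for ordered Lamb dipoles with a common axis.

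For $s<1$ there is no general theory of global smooth solutions. For vortices of radius $\varepsilon$, the local theory guarantees smoothness only for a time of order $\varepsilon^p$. The localization results [5, 16, 27] do not give solutions that stay smooth on an interval independent of $\varepsilon$. To our knowledge, all global classical solutions of finite energy found so far are steady, rotating or travelling [2, 3, 4, 17, 19]. Other global motions are known for patches [9, 18, 20].

This leaves two problems. Can smooth travelling waves or vortices be superposed for all large times? Can an arbitrary solution of (1.2) be desingularized by smooth solutions? We answer both affirmatively.

If $\Theta(x_1-t,x_2)$ solves (1.1) and $c\in\mathbb C\setminus\{0\}$, then $\Theta_c(x):=|c|\,\Theta(\bar cx/|c|)$ travels with velocity $c$. Our first result gives multi-solitons, with no symmetry assumption.

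**Theorem 1.** *Let $0<s\le1$. There is a nonzero travelling wave $\Theta\in C_c^\infty(\mathbb R^2)$ with the following property. For any distinct $c_1,\dots,c_n\in\mathbb C\setminus\{0\}$ and any $b_1,\dots,b_n\in\mathbb C$, there are $T_0$ and a smooth solution of (1.1) on $\mathbb R^2\times[T_0,\infty)$, compactly supported in $x$, such that for every $k$*
$$\Big\|\omega(t)-\sum_{\ell=1}^n\Theta_{c_\ell}(\cdot-b_\ell-c_\ell t)\Big\|_{H^k}\le C_k\,t^{1-p}.$$

Any of the sufficiently separated vortex pairs of §3.3 can serve as $\Theta$, once it is normalized to unit speed.

We call *profile* a nonzero, radial, nonincreasing function $U\in C_c^\infty(B_1)$. If $a\in\mathbb C^N$ has distinct entries and
$$V(a)=\lambda a,\qquad \operatorname{Re}\lambda=1/p, \tag{1.3}$$
then $t^\lambda a$ is an expanding self-similar solution of (1.2).

**Theorem 2.** *Let $0<s\le1$, let $U$ be a profile of unit mass, let $a$ satisfy (1.3), and let $0<\beta<1/p$. There are $T_0$ and a smooth solution of (1.1) on $\mathbb R^2\times[T_0,\infty)$, compactly supported in $x$, such that for every $k$*
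$$\Big\|\omega(t)-\sum_{j=1}^N\kappa_jU(\cdot-\xi_j(t))\Big\|_{H^k}\le \frac{C_k}{t},\qquad\text{where }\ |\xi(t)-t^\lambda a|\le t^{-\beta}.$$

Such configurations exist for every $s$ (compare [13]). Take a positively oriented triangle of area $A$ with distinct side lengths $l_j$, where $l_j$ is opposite to $a_j$. System (1.2) gives
$$\frac{d}{dt}l_1^2=4\gamma_sA\kappa_1(l_2^{-p}-l_3^{-p}),$$
and cyclically. Choose $\kappa_1=l_1^2/(l_2^{-p}-l_3^{-p})$, and cyclically. The three sides then have the same positive logarithmic derivative, so $V_j(a)=\lambda a_j+b$ with $\operatorname{Re}\lambda>0$. A translation and a dilation give (1.3).

**Theorem 3.** *Let $0<s\le1$, let $U$ be a profile of unit mass, and let $\xi^0$ be a collisionless solution of (1.2) on $[0,T]$. For all small $\varepsilon>0$ there is a smooth solution of (1.1) on $\mathbb R^2\times[0,T]$ of the form*
$$\omega_\varepsilon(x,t)=\sum_{j=1}^N\frac{\kappa_j}{\varepsilon^2}\,(U+\phi_j^\varepsilon)\Big(\frac{x-\xi^\varepsilon_j(t)}{\varepsilon},t\Big).$$
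*Here $|\xi^\varepsilon-\xi^0|\le C\varepsilon^2$, each $\phi^\varepsilon_j(\cdot,t)$ is supported in $B_2$, and $\|\phi_j^\varepsilon(\cdot,t)\|_{C^k}\le C_k\varepsilon^p$ for every $k$.*

We make no claim about the stability of these solutions, or about their behavior for $t<T_0$.

The strategy is that of [12]. One first improves the ansatz by inverting the linearized operator at a radial vortex, adjusting the centers to remove the first Fourier mode. One then controls the remainder by a weighted quadratic form adapted to the deformed core.

For $s<1$ we must also control the derivatives of the remainder during an unbounded number of turns of the cores. To do so, we carry the improvement to infinite order, at the level of area-preserving maps. In the resulting coordinates the approximate flow is a circular shear, which makes derivatives grow only polynomially.

Several other ingredients have earlier sources.

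- The normal form is an instance of averaging to all orders [22]. High order expansions of interacting vortices appear in [14].
- Solving backwards from infinity is standard for multi-solitons [24]. It was combined with high order approximations in [21, 26].
- The two quadratic forms of Section 4 are second variations of the angular momentum [29] and of Arnold's energy–Casimir functional [15]. Moments adapted to the streamlines are used in [25].
- Transported vector fields go back to [7], and the cancellation (2.1) is the one exploited in [6].

The next section describes the scheme of the proofs.

## 2. Scheme of the construction

### 2.1. Notation

We write $y=re^{i\theta}$, $q_0=|y|^2/2$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. The bracket is invariant under maps with Jacobian one. We have
$$\{f,q_0\}=\partial_\theta f,\qquad \{H,f\}=-r^{-1}H'(r)\,\partial_\theta f\quad\text{for radial }H.$$

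A function is *balanced* if its mean vanishes on every circle centered at $0$. On balanced functions $\partial_\theta$ has the inverse
$$\partial_\theta^{-1}f(y)=\frac1{2\pi}\int_0^{2\pi}\alpha\, f(e^{i\alpha}y)\,d\alpha,$$
which is bounded on every $C^k(\bar B_R)$.

For a profile $U=F(q_0)$ we put
$$W=-F'(q_0)\ge0,\qquad \|\eta\|_W^2=\int W\eta^2\,dy,$$
summing over components when $\eta$ is a vector. Note that $\{f,U\}=-W\partial_\theta f$.

For $f\in C_c^\infty$ and smooth $g$, regularizing $G$ and using that $\nabla G$ is odd gives
$$\int\{G*f,g\}f=\frac12\iint\nabla^\perp G(x-x')\cdot\big(\nabla g(x)-\nabla g(x')\big)f(x)f(x')\,dx\,dx'. \tag{2.1}$$
The integral converges absolutely because $p<4$.

We use the standard local theory for (1.1), see [6, 8]. Data in $C_c^\infty$ generate a unique smooth, compactly supported solution in both time directions. It continues as long as its $H^4$ norm is bounded, and
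$$\Big|\frac d{dt}\|\omega\|_{H^k}\Big|\le C\|\omega\|_{H^4}\|\omega\|_{H^k},\qquad k\ge4. \tag{2.2}$$
Here $C$ depends on $k$ and on the area of the support. Inequality (2.2) follows from (2.1) and the usual product estimates.

### 2.2. Approximate solutions

Fix a profile $U$ and strengths $\kappa_j\ne0$. A *frame* on an interval $J\subset[1,\infty)$ is a family of smooth maps
$$\Phi_j(y,t)=\xi_j(t)+\Xi_j(y,t),\qquad y\in\bar B_2,\quad j=1,\dots,N,$$
with the following properties.

**(F)** We have $\det D\Xi_j=1$ and $|D\Xi_j-\mathrm{Id}|\le\frac12$. The sets $\Phi_j(\bar B_2,t)$ are at mutual distance at least $1$. The maps $\Xi_j$ and $\partial_t\Phi_j$ are bounded in every $C^k(\bar B_2)$, uniformly on $J$.

The associated approximate solution is
$$\bar\omega=\sum_j\kappa_j\,U\circ\Phi_j^{-1},\qquad \bar\psi=G*\bar\omega .$$
Its velocity in the coordinates $y$ is divergence free, so it has a stream function $H_j$:
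$$\nabla^\perp H_j=(D\Phi_j)^{-1}\big((\nabla^\perp\bar\psi)\circ\Phi_j-\partial_t\Phi_j\big).$$
The *residual* of the frame is
$$\mathcal R_j:=\partial_\theta H_j=\big(\partial_tQ_j+\{\bar\psi,Q_j\}\big)\circ\Phi_j,\qquad Q_j=q_0\circ\Phi_j^{-1}. \tag{2.3}$$
It is always balanced, so no obstruction will arise in Fourier mode zero. We ask that it be negligible.

**(R)** $\|\mathcal R_j(t)\|_{C^k(\bar B_2)}\le C_{k,M}\,t^{-M}$ for all $k$ and $M$.

### 2.3. The remainder

Put $E_j=\partial_\theta^{-1}\mathcal R_j$. Then $H_j-E_j$ is radial, and we set $\Omega_j=-r^{-1}\partial_r(H_j-E_j)$. This function is smooth and radial, with bounded derivatives.

Suppose that $\omega$ is supported in $\bigcup_j\Phi_j(B_2)$, and write $\omega\circ\Phi_j=\kappa_j(U+\phi_j)$. Equation (1.1) becomes
$$\partial_t\phi_j+\Omega_j\partial_\theta\phi_j+\{(\mathcal G\phi)_j+E_j,\;U+\phi_j\}=0, \tag{2.4}$$
where
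$$(\mathcal G\phi)_j(y)=\sum_k\kappa_k\int G\big(\Phi_j(y)-\Phi_k(y')\big)\phi_k(y')\,dy'.$$

For balanced $\eta,\eta'$ define
$$(\mathcal A\eta)_j=\Omega_j\eta_j-(\mathcal G(W\eta))_j,\qquad \mathcal Q_t(\eta,\eta')=\sum_j\kappa_j\int W\eta_j'\,(\mathcal A\eta)_j .$$
The form $\mathcal Q_t$ is symmetric. The substitution $\phi=W\eta$ in the linear part of (2.4) leads to
$$\partial_t\eta+\partial_\theta\mathcal A\eta=g. \tag{2.5}$$
Our last requirement is a polynomial bound for this system.

**(S)** There is $C_0$ such that, for every $[t,T_2]\subset J$, every smooth balanced solution of (2.5) on $[t,T_2]$ with $\eta(T_2)=0$ satisfies
$$\|\eta(t)\|_W\le C_0\int_t^{T_2}\tau^{C_0}\|g(\tau)\|_W\,d\tau .$$

**Proposition 2.1.** *Assume (F), (R) and (S) on a closed, possibly unbounded, interval $J$. Then (1.1) has a smooth solution on $J\cap[T_0,\infty)$, supported in $\bigcup_j\Phi_j(\bar B_{3/2})$, such that*
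$$\|\omega(t)-\bar\omega(t)\|_{H^k}\le C'_{k,M}\,t^{-M}\qquad\text{for all }k,M.$$
*The numbers $T_0$ and $C'_{k,M}$ depend only on $s$, $U$, the $\kappa_j$ and the constants in the hypotheses.*

Section 3 constructs frames satisfying (R), and Section 4 verifies (S). Proposition 2.1 is proved in Section 5, and the theorems in Section 6.

## 3. Construction of the approximations

### 3.1. The linearized operator at a radial vortex

For a profile $U$ let
$$\Psi=G*U,\qquad \Omega=-\Psi'(r)/r,\qquad L\eta=\Omega\eta-G*(W\eta).$$
Differentiating $\Psi=G*U$ shows that $L(v\cdot y)=0$ for all $v\in\mathbb R^2$.

**Lemma 3.1.** *The function $\Omega$ is smooth and positive. The balanced elements of $\ker L$ are the functions $v\cdot y$. There are $c_0,C>0$ such that, for balanced $\eta$,*
$$\int W\eta\,L\eta\ \ge\ c_0\|\eta\|_W^2-C\Big|\int W\eta\,y\Big|^2. \tag{3.1}$$
*For every balanced $f\in C^\infty(\bar B_2)$ there are a balanced $\eta\in C^\infty(\bar B_2)$ and $v\in\mathbb R^2$ with*
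$$\partial_\theta L\eta+v\cdot y=f. \tag{3.2}$$
*They depend linearly and continuously on $f$, and $v=0$ if $f(-y)=f(y)$.*

*Proof.* On Fourier mode $m\ge1$, convolution with $G$ has the following kernel with respect to $r'dr'$:
$$G_m(r,r')=\int_0^{2\pi}G(r-r'e^{i\alpha})\cos m\alpha\,d\alpha=\frac{\gamma_srr'}{m}\int_0^{2\pi}\frac{\sin\alpha\,\sin m\alpha}{|r-r'e^{i\alpha}|^p}\,d\alpha,\qquad r\ne r'.$$
Hence $G_1>0$. Since $|\sin m\alpha|\le m|\sin\alpha|$, we also have $|G_m|<G_1$ for $m\geq2$. The identity $Ly_1=0$ reads
$$\Omega(r)\,r=\int G_1(r,r')W(r')\,r'^2\,dr', \tag{3.3}$$
so $\Omega(r)>0$ for $r>0$. At the origin, $2\Omega(0)=-\Delta\Psi(0)=\int\nabla G\cdot\nabla U>0$.

The operator $\Omega^{-1}G*(W\,\cdot)$ is compact and self-adjoint on $L^2(W\Omega\,dy)$, and it commutes with rotations. Let $h(r)e^{im\theta}$, with $h$ real and $m\ge1$, be an eigenfunction with eigenvalue $\nu\ge1$. Take absolute values in the eigenvalue equation and integrate against $W\Omega\, r^2dr$. By (3.3),
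$$\nu\int W\Omega|h|\,r^2dr\le\int W\Omega|h|\,r^2dr .$$
The inequality is strict unless $m=1$ and $h$ has one sign on $\{W>0\}$. Thus $\nu=1$ and $m=1$. The same argument applies to $h-cr$, with $c$ chosen to make this function orthogonal to $r$, and gives $h=cr$. This identifies the kernel, and compactness gives (3.1).

To solve (3.2), let $w\cdot y$ be the $L^2(W)$ projection of $\partial_\theta^{-1}f$ onto the linear functions. It vanishes when $f$ is even. The Fredholm alternative gives a solution $\eta\in L^2(W)$, orthogonal to the kernel, of
$$\Omega\eta=G*(W\eta)+\partial_\theta^{-1}f-w\cdot y .$$
This formula defines $\eta$ on all of $\bar B_2$. Convolution with $G$ gains $2s$ derivatives and $W\in C_c^\infty(B_1)$, so iteration bounds every Sobolev norm of $\eta$. Applying $\partial_\theta$ gives (3.2) with $v=w^\perp$. ∎

### 3.2. Well separated vortices

Let
$$d(\xi)=\Big(\sum_{j<k}|\xi_j-\xi_k|^{-2}\Big)^{-1/2},$$
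which is comparable to the least distance between the points. In this subsection $S^m$ denotes the smooth functions on $\bar B_3\times\{d>10\}$ such that
$$|\partial_y^\alpha\partial_\xi^\beta f|\le C_{\alpha\beta}\,d^{-m-|\beta|}\qquad\text{for all }\alpha,\beta.$$
We write $S_c^m$ for those supported in $|y|\le5/2$. Functions of $\xi$ alone are included, so $V\in S^{p-1}$.

We use two standard tools. The first is a fixed continuous linear extension operator from $C^\infty(\bar B_2)$ to $C_c^\infty(B_{5/2})$. The second is Borel summation: given $f_n\in S^{m+n}$, there is $f$ with $f-\sum_{n<n_0}f_n\in S^{m+n_0}$ for all $n_0$. One takes $f=\sum\chi(d/R_n)f_n$, where $\chi$ vanishes near $0$ and equals $1$ near infinity, and $R_n\to\infty$ fast enough.

**Proposition 3.1.** *Let $U$ have unit mass. There are area-preserving maps $\Xi_j(\cdot,\xi)$ and a vector field $\mathcal V(\xi)$ such that*
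$$\Xi_j-\mathrm{id}\in S^p_c,\qquad \mathcal V-V\in S^{p+1},$$
*and the following holds. If $\dot\xi=\mathcal V(\xi)$, then the residual of $\Phi_j=\xi_j+\Xi_j(\cdot,\xi)$ is $O(d^{-M})$ in $C^k(\bar B_2)$ for all $k$ and $M$.*

*Proof.* Let $h=(h_j)\in S_c^p$ and $v=(v_j(\xi))\in S^{p-1}$. Let $\Xi_j$ be the time-one flow of $\nabla^\perp h_j$, and put $q_j=q_0\circ\Xi_j^{-1}$. If $\dot\xi=v(\xi)$, then (2.3) gives $\mathcal R_j=R_j\circ\Xi_j$, where
$$R_j=v\cdot\nabla_\xi q_j-v_j\cdot\nabla_y q_j+\{\psi_j,q_j\},\qquad \psi_j(y)=\sum_k\kappa_k\,(G*F(q_k))(y+\xi_j-\xi_k).$$

Add to $(h,v)$ a pair $(h',v')\in S_c^m\times S^m$ with $m\ge p$. Put $\eta_j=\partial_\theta h_j'$, and write $\delta$ for the resulting increments. The variational equation of the flow gives
$$\delta\Xi_j=\nabla^\perp h_j',\qquad \delta q_j=-\eta_j,\qquad \delta F(q_j)=W\eta_j\qquad \text{mod }S_c^{m+p}. \tag{3.4}$$

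To compute $\delta\mathcal R_j$ we use the following facts.

- The functions $q_j-q_0$ and $\Xi_j-\mathrm{id}$ lie in $S^p$.
- The functions $v$, $\nabla\psi_j-\kappa_j\nabla\Psi$ and $R_j$ lie in $S^{p-1}$.
- For $k\ne j$, the velocity induced on core $j$ by $\delta F(q_k)$ lies in $S^{m+p-1}$.

Since $p-1\geq1$, only three terms survive modulo $S^{m+1}$:
$$\delta\mathcal R_j\equiv\kappa_j\{\Psi,-\eta_j\}+\kappa_j\{G*(W\eta_j),q_0\}-v_j'\cdot y=-\kappa_j\partial_\theta L\eta_j-v_j'\cdot y. \tag{3.5}$$

Start with $h=0$ and $v=V$. As $U$ is radial with unit mass, $\nabla\Psi-\nabla G=O(|x|^{-p-1})$ at infinity, with the corresponding bounds for derivatives. Therefore
$$\mathcal R_j=y\cdot\Big(\sum_{k\ne j}\kappa_k\nabla^\perp\Psi(y+\xi_j-\xi_k)-V_j\Big)=y\cdot B_j(\xi)y\quad\text{mod }S^{p+1},$$
for a matrix $B_j\in S^p$.

Suppose that $\mathcal R_j$ satisfies the $S^m$ bounds on $\bar B_2$. It is balanced, so Lemma 3.1 solves
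$$\kappa_j\partial_\theta L\eta_j+v_j'\cdot y=\mathcal R_j .$$
Let $h_j'$ be the extension of $\partial_\theta^{-1}\eta_j$. By (3.5), the new residual satisfies the $S^{m+1}$ bounds on $\bar B_2$. At the first step, $m=p$, the leading term is even, so $v'\in S^{p+1}$.

Let $(h,\mathcal V)$ be the Borel sum of the starting pair and all the corrections. It differs from the $n$-th iterate by an element of $S^{p+n}$. By (3.5), its residual satisfies the $S^{p+n}$ bounds on $\bar B_2$ for every $n$. ∎

### 3.3. A travelling pair

Travelling pairs are known [2, 3, 19]. We need smooth ones in normal form, so we include a construction. Fix a profile $U_0=F_0(q_0)$ with $F_0'(0)<0$, and let $W_0,\Psi_0,\Omega_0,L_0$ be the associated objects.

**Lemma 3.2.** *For all large $D$ there are a profile $U$, a number $c_D>0$ and an area-preserving map $\Xi_+^*$ on $\bar B_3$ such that the frame*
$$\Phi_\pm^*=c_Dt\pm\tfrac{iD}2+\Xi_\pm^*,\qquad \Xi_-^*(y)=\overline{\Xi_+^*(\bar y)},\qquad\kappa_\pm=\pm1,$$
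*has zero residual on $\bar B_3$. As $D\to\infty$, we have $c_D\to0$, and $U\to U_0$, $\Xi_+^*\to\mathrm{id}$ in every $C^k$.*

*Proof.* Write $\Psi_0=P(q_0)$. Extend $P$ and $F_0$ smoothly to slightly negative arguments, where both remain decreasing.

On $C(\bar B_4)$, the operator $L_0$ is Fredholm of index zero and symmetric with respect to $W_0\,dy$. If $u\in\ker L_0$ and $W_0u=0$, then $u=0$. Hence the range of $L_0$ is the $W_0$-orthogonal complement of its kernel, and the kernel is a complement of the range.

We work with functions even in $y_1$. By Lemma 3.1, the kernel is then spanned by $y_2$ and finitely many smooth radial functions. We write the span of the latter as $\{\zeta(q_0):\zeta\in\mathcal Z\}$, where $\mathcal Z\subset C^\infty(\mathbb R)$ has the same dimension.

We look for $u$ orthogonal to the kernel, $\zeta\in\mathcal Z$ and $c\in\mathbb R$ such that $q=q_0+u$ satisfies
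$$(P+\zeta)(q)=G*F_0(q)-cy_2-\int\big[G(y+iD-\bar y')-G(iD)\big]F_0(q(y'))\,dy'. \tag{3.6}$$
The last term is $O(D^{1-p})$ as a $C^1$ map of $u$. Without it, $(u,\zeta,c)=0$ is a solution, and the linearization $-L_0u+\zeta(q_0)+cy_2$ is an isomorphism. The contraction principle therefore gives a solution of size $O(D^{1-p})$.

Since $P+\zeta$ has negative derivative and $G$ is smoothing, $u$ is bounded in every $C^k$, uniformly in $D$. By interpolation it tends to zero in every $C^k$. Differentiate (3.6) in $y_2$ and integrate against $F_0(q)$. The first two terms drop out, and we find
$$c_D:=c=\gamma_sD^{1-p}\Big(\int U_0+o(1)\Big)>0.$$

Up to a constant, the right side of (3.6) is the stream function of the pair in the moving frame, near the upper core. It remains to find an area-preserving map $\Xi_+^*$ that makes $q$ radial.

The Morse lemma gives a map $\Sigma$, close to the identity, with $q\circ\Sigma=q_0+\min q$. Let $\mathcal J$ be its Jacobian, and let $\bar{\mathcal J}(r)$ be the mean of $\mathcal J$ over circles. Define
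$$\Sigma_1(re^{i\theta})=\varrho(r)\,e^{i(\theta+\alpha(y))},\qquad \varrho(r)^2=2\int_0^r\bar{\mathcal J}(r')\,r'dr',\qquad \alpha=\partial_\theta^{-1}\big(\mathcal J/\bar{\mathcal J}-1\big).$$
This map is smooth, is close to the identity, and sends circles to circles. Its Jacobian is $\varrho\varrho'(1+\partial_\theta\alpha)/r=\mathcal J$. We take $\Xi_+^*=\Sigma\circ\Sigma_1^{-1}$ and $U=F_0(q\circ\Xi^*_+)$. The lower core follows by reflection. ∎

Whenever we deal with pairs, $U=F(q_0)$ and $W$ refer to this new profile. A star marks the objects of Section 2 associated with $\Phi^*$. For $v\in\mathbb R^2$ define the translation modes and the moments
$$Z_j^v=y\cdot(D\Xi_j^*)^{-1}v,\qquad Z^v=(Z_+^v,Z_-^v),\qquad \mu_j(\eta)=\int W\eta_j\,\Xi_j^*\,dy.$$
The functions $Z_j^v$ are balanced, because $(D\Xi_j^*)^{-1}v$ is divergence free. We also put
$$I=\mu_+-\mu_-,\qquad X=\mu_++\mu_- .$$
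These measure the perturbations of the impulse and of the position of the pair.

**Lemma 3.3.** *For large $D$ and all balanced $\eta$ the following hold.*

*(a) We have $\mu_j(Z^v)=v\int U$. For any smooth $f$,*
$$v\cdot\mu_j(\partial_\theta f)=-\int Wf_j\,Z_j^{v^\perp}. \tag{3.7}$$
*Moreover, $\mathcal Q^*(Z^v,\eta)=0$ and $I(\partial_\theta\mathcal A^*\eta)=0$.*

*(b) For some $c_0,C>0$, we have $\mathcal Q^*(\eta,\eta)\ge c_0\|\eta\|_W^2-C|\mu_+(\eta)|^2-C|\mu_-(\eta)|^2$.*

*(c) Let $w\in\mathbb R^2$, and let $f\in C^\infty(\bar B_2)^2$ be balanced with $I(f)=0$. Then there are a smooth balanced $\eta$ and $v\in\mathbb R^2$, linear and continuous in $(f,w)$, such that*
$$\partial_\theta\mathcal A^*\eta+Z^v=f\ \text{ on }\bar B_2,\qquad I(\eta)=w .$$

*Proof.* (a) Let $q_j^*=q_0\circ(\Xi_j^*)^{-1}$. Then
$$Z_j^v=(v\cdot\nabla q_j^*)\circ\Xi_j^*,\qquad WZ_j^v=-\big(v\cdot\nabla F(q_j^*)\big)\circ\Xi_j^*.$$
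Integration by parts gives the value of $\mu_j(Z^v)$. By invariance of the bracket,
$$\partial_\theta(v\cdot\Xi^*_j)=\{v\cdot x,q_j^*\}\circ\Xi_j^*=Z_j^{v^\perp},$$
which gives (3.7).

The stream function of the pair in the moving frame has zero bracket with $q_j^*$. Differentiating this identity in the direction $v$ gives $\partial_\theta\mathcal A^*Z^v=0$. So $\mathcal A^*Z^v$ is radial, and $\mathcal Q^*(Z^v,\eta)=0$. Finally, by (3.7),
$$v\cdot I(\partial_\theta\mathcal A^*\eta)=-\mathcal Q^*(\eta,Z^{v^\perp})=0.$$

(b) Use the variables $f_j=W^{1/2}\eta_j$, which are balanced elements of the fixed space $L^2(B_1)$. As $D\to\infty$, we have $W^{1/2}\to W_0^{1/2}$ and $\Omega_\pm^*\to\pm\Omega_0$ uniformly. Also
$$\big|G(\Xi_j^*(y)-\Xi_j^*(y'))-G(y-y')\big|\le o(1)\,|y-y'|^{2-p}.$$
The interaction of the two cores is $O(D^{-p})\|f\|_{L^2}^2$, since $\int W\eta_j=0$.

By Schur's test, $\mathcal Q^*$ converges in norm to two copies of the form in (3.1). The moments $\mu_j$ converge to the corresponding moments. In the variable $f$, inequality (3.1) holds for all balanced $f\in L^2(B_1)$, because $\Omega_0>0$ on $\{W_0=0\}$. This proves (b).

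(c) Minimize
$$\tfrac12\mathcal Q^*(\eta,\eta)-\sum_j\kappa_j\int W\eta_j\,\partial_\theta^{-1}f_j$$
over balanced $\eta$ with $\mu_\pm(\eta)=\pm w/2$. By (a) and (b) there is a unique minimizer, and it is linear in the data. With Lagrange multipliers $w_j\in\mathbb R^2$, it satisfies
$$\Omega_j^*\eta_j=\Pi\big[(\mathcal G^*(W\eta))_j+\partial_\theta^{-1}f_j+w_j\cdot\Xi_j^*\big],$$
where $\Pi$ removes the means over circles.

As in Lemma 3.1, this formula defines $\eta$ on $\bar B_2$ and bounds all its derivatives. Applying $\partial_\theta$ gives
$$\partial_\theta(\mathcal A^*\eta)_j+Z_j^{v_j}=f_j,\qquad v_j=-w_j^\perp.$$
Now apply $I$. By (a), $(v_+-v_-)\int U=I(f)=0$, so $v_+=v_-$. ∎

### 3.4. Several pairs

Fix a large $D$. The $\ell$-th pair is obtained from Lemma 3.2 by a rotation and a change of amplitude. With $\varsigma_\ell=c_\ell/|c_\ell|$, its centers, strengths and maps are
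$$\xi^*_\pm=b_\ell+c_\ell t\pm i\varsigma_\ell D/2,\qquad \kappa_\pm=\pm|c_\ell|/c_D,\qquad y\mapsto\varsigma_\ell\,\Xi_\pm^*(\bar\varsigma_\ell y).$$

We label the $2n$ cores by $j$, call their maps $\Xi_j^*$ again, and write $\ell$ for the pair containing core $j$. Starred operators now act on each pair separately, and Lemma 3.3 holds for each pair.

Here $S^m$ denotes the functions of $(y,t)$, defined for large $t$, with
$$|\partial_y^\alpha\partial_t^lf|\le C_{\alpha l}\,t^{-m-l}\qquad\text{for all }\alpha,l.$$
The class $S^m_c$ is defined as before.

**Proposition 3.2.** *There are $z_\ell(t)\in S^{p-1}$ and area-preserving maps $\Sigma_j$ with $\Sigma_j-\mathrm{id}\in S_c^p$ such that*
$$\Phi_j=\xi_j^*+z_\ell+\Xi_j^*\circ\Sigma_j$$
*satisfies (F) and (R) for large $t$.*

*Proof.* Let $\Sigma_j$ be the time-one flow of $\nabla^\perp h_j$, where $h_j\in S^p_c$, and put $q_j=q_0\circ\Sigma_j^{-1}$. Then $\mathcal R_j=R_j\circ\Sigma_j$, where
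$$R_j=\partial_tq_j+\Omega_j^*\partial_\theta q_j+\big\{(\mathcal G^*(F(q)-U))_j,\,q_j\big\}+(D\Xi_j^*)^{-1}(u_\ell-\dot z_\ell)\cdot\nabla q_j .$$
Here $u_\ell$ is the velocity induced by the other pairs, evaluated at $\xi_j^*+z_\ell+\Xi_j^*(y)$. Those pairs have zero total mass and lie at distance comparable to $t$. Hence $u_\ell\in S^p$, and its gradient lies in $S^{p+1}$.

Add to $(h,z)$ a pair $(h',z')\in S_c^\nu\times S^{\nu-1}$ with $\nu\ge p$, and put $\eta=\partial_\theta h'$. Formula (3.4) holds, with $\Sigma_j$ and $\nu$ in place of $\Xi_j$ and $m$. The quantities $q_j-q_0$, $u_\ell$, $\dot z_\ell$ and $R_j$ lie in $S^p$. The increment $\delta u_\ell$ lies in $S^{\nu+p}$, because $\delta F(q_k)$ has zero mass and $z'$ enters with a factor in $S^{p+1}$. Thus, on each pair,
$$\delta\mathcal R=-\big(\partial_t\eta+\partial_\theta\mathcal A^*\eta+Z^{\dot z'}\big)\qquad\text{mod }S^{\nu+p}. \tag{3.8}$$

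Start with $h=0$. Choose $z_\ell\in S^{p-1}$ so that $\dot z_\ell$ is the velocity induced at $b_\ell+c_\ell t$ by the other unperturbed pairs. Then $\mathcal R\in S^{p+1}$.

Suppose that $\mathcal R$ satisfies the $S^m$ bounds on $\bar B_2$, with $m\ge p+1$. On each pair, use Lemma 3.3(c) to solve
$$\partial_\theta\mathcal A^*\eta^1+Z^{v^1}=0,\qquad I(\eta^1)=-\int_t^\infty I(\mathcal R)\,d\tau .$$
Then $\eta^1,v^1\in S^{m-1}$ and $I(\mathcal R-\partial_t\eta^1)=0$. We can therefore also solve
$$\partial_\theta\mathcal A^*\eta^2+Z^{v^2}=\mathcal R-\partial_t\eta^1,\qquad I(\eta^2)=0,$$
with $\eta^2,v^2\in S^m$.

Let $h'$ be the extension of $\partial_\theta^{-1}(\eta^1+\eta^2)$, and let $z'=-\int_t^\infty(v^1+v^2)\,d\tau$. By (3.8) with $\nu=m-1$, the new residual on $\bar B_2$ equals $-\partial_t\eta^2$ modulo $S^{m-1+p}$. Since $p\geq2$, it lies in $S^{m+1}$. Borel summation in $t$ finishes the proof as in Proposition 3.1. ∎

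## 4. Weighted $L^2$ estimates

### 4.1. Separated vortices

Here the weighted norm itself is almost conserved, because each core is almost invariant under rotations.

**Lemma 4.1.** *Let $\dot\xi=\mathcal V(\xi)$ and $d(\xi(t))^p\ge t/A$ on $J$. If $\inf J$ is large in terms of $A$, then the frame of Proposition 3.1 satisfies (F), (R) and (S). The constants depend on $A$, but not otherwise on $\xi$ or $J$.*

*Proof.* Only (S) needs an argument. Since $W$ and $\Omega_j$ are radial, (2.5) gives
$$\frac12\frac d{dt}\|\eta\|_W^2=\sum_j\int W\eta_j\,\partial_\theta(\mathcal G(W\eta))_j+\sum_j\int W\eta_jg_j.$$

Because $\int W\eta_k=0$, a core $k\neq j$ contributes at most $Cd^{-p}\|\eta\|_W^2$ to the $j$-th term of the first sum.

The self-interaction is
$$\kappa_j\int\{G*f,q_j\}f,\qquad f=(W\eta_j)\circ\Xi_j^{-1},\quad q_j=q_0\circ\Xi_j^{-1}.$$
The right side of (2.1) vanishes when $g=q_0$, and $\|q_j-q_0\|_{C^2}\le Cd^{-p}$. So this term has the same bound. We obtain
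$$\Big|\frac d{dt}\|\eta\|_W^2\Big|\le\frac{C}{t}\|\eta\|_W^2+2\|\eta\|_W\|g\|_W,$$
and (S) follows from Gronwall's inequality. ∎

### 4.2. Pairs

Within a pair the strain does not decay, and the preceding argument would only give an exponential bound. We use the form $\mathcal Q_t$ instead.

**Lemma 4.2.** *The frame of Proposition 3.2 satisfies (S) for large $t$.*

*Proof.* As bilinear forms on balanced functions with the norm $\|\cdot\|_W$, we claim that
$$\|\mathcal Q_t-\mathcal Q^*\|\le Ct^{-p},\qquad\|\partial_t\mathcal Q_t\|\le Ct^{-p-1}. \tag{4.1}$$
Indeed, $\Omega_j-\Omega_j^*\in S^p$. Within a pair, the kernels differ from the starred ones by $O(t^{-p}|y-y'|^{2-p})$, and a time derivative gains a factor $t^{-1}$. Between different pairs, $\int W\eta_j=0$ allows us to subtract from the kernel any function of $y$ alone or of $y'$ alone. After doing so, the kernel lies in $S^p$. This proves (4.1).

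Let $I$ and $X$ collect the moments of all the pairs. On each pair write $\eta=Z^v+\eta^\perp$ with $X(\eta^\perp)=0$. Then $|v|$ is a constant multiple of the size of that pair's $X(\eta)$, and $I(\eta^\perp)=I(\eta)$. By Lemma 3.3,
$$\mathcal Q^*(\eta,\eta)=\mathcal Q^*(\eta^\perp,\eta^\perp)\ge c_0\|\eta^\perp\|_W^2-C|I(\eta)|^2.$$

Set
$$\mathcal N=\mathcal Q_t(\eta,\eta)+\Lambda|I(\eta)|^2+\Lambda t^{-2}|X(\eta)|^2 .$$
Take $\Lambda$ large, and then $t$ large. By (4.1) and $p\ge2$, the quantity $\mathcal N$ is comparable to $\|\eta^\perp\|_W^2+t^{-2}|X(\eta)|^2$. In particular,
$$\|\eta\|_W\le Ct\,\mathcal N^{1/2}.$$

Now let $\eta$ solve (2.5). Since $\int W(\mathcal A\eta)_j\,\partial_\theta(\mathcal A\eta)_j=0$,
$$\frac d{dt}\mathcal Q_t(\eta,\eta)=(\partial_t\mathcal Q_t)(\eta,\eta)+2\mathcal Q_t(\eta,g)=O\big(t^{-1}\mathcal N+t\,\mathcal N^{1/2}\|g\|_W\big).$$

By (3.7),
$$\kappa_j\,v\cdot\frac d{dt}\mu_j(\eta)=\mathcal Q_t(\eta,Z_j^{v^\perp})+\kappa_j\,v\cdot\mu_j(g),$$
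where $Z_j^{v^\perp}$ is viewed as a vector with one nonzero component. Replacing $\mathcal Q_t$ by $\mathcal Q^*$ costs $Ct^{-p}\|\eta\|_W|v|$. The term $\mathcal Q^*(\eta,Z_j^{v^\perp})$ is $O(\|\eta^\perp\|_W|v|)$, and its sum over the two cores of a pair is zero. Therefore
$$\Big|\frac{d}{dt}I(\eta)\Big|\le \frac{C}{t}\mathcal N^{1/2}+C\|g\|_W,\qquad \Big|\frac{d}{dt}X(\eta)\Big|\le C\mathcal N^{1/2}+C\|g\|_W.$$

Altogether,
$$|\dot{\mathcal N}|\le Ct^{-1}\mathcal N+Ct\,\mathcal N^{1/2}\|g\|_W,$$
and Gronwall's inequality gives (S). ∎

## 5. A priori bounds and proof of Proposition 2.1

First let $J=[T_1,T_2]$. We solve (1.1) backwards from $\omega(T_2)=\bar\omega(T_2)$. Write $\|\cdot\|_k$ for the $H^k(B_2)$ norm, and put $\varphi=\mathcal G\phi$.

Fix $k\ge5$ and a large $M$. Assume that on $[t_1,T_2]$
$$\operatorname{supp}\omega(t)\subset\bigcup_j\Phi_j(\bar B_{3/2}),\qquad\|\phi(t)\|_k\le t^{-M}. \tag{5.1}$$
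We shall improve both bounds. Constants $C$ may depend on $k$ and $M$. The exponents $C_1,C_2,\dots$ do not depend on $M$. No constant depends on $t_1$, $T_1$ or $T_2$.

### 5.1. The support

Along the characteristics of (2.4),
$$\frac d{dt}q_0=\partial_\theta(\varphi_j+E_j)=O(t^{-M}).$$
At time $T_2$ the support of $U+\phi_j$ lies in $B_1$. Hence it stays in $B_{5/4}$ when $t_1$ is large.

### 5.2. The $L^2$ norm

The function $\phi$ need not be divisible by $W$, so we split it. Define $\eta$ on $\bar B_2$ by
$$\partial_t\eta_j+\Omega_j\partial_\theta\eta_j=\partial_\theta\varphi_j,\qquad\eta(T_2)=0.$$
It is smooth and balanced. Put $\rho=\phi-W\eta$. Since $\{\varphi_j,U\}=-W\partial_\theta\varphi_j$, equation (2.4) gives
$$\partial_t\rho_j+\Omega_j\partial_\theta\rho_j=-\{\varphi_j,\phi_j\}-\{E_j,U+\phi_j\},\qquad\rho(T_2)=0 .$$

By (5.1) and (R), the right side is $O(t^{-2M})$ in $H^1$. The flow of $\Omega_j\partial_\theta$ between times $t\le\tau$ rotates each circle. It preserves area, and it and its inverse have Lipschitz constant at most $C\tau$. Hence
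$$\|\rho(t)\|_1\le Ct^{2-2M}.$$

Now $\eta$ solves (2.5) with $g=\partial_\theta\mathcal G\rho$, and $\|g\|_W\le C\|\rho\|_1$. From (S) we get
$$\|\phi(t)\|_0\le C\|\eta(t)\|_W+\|\rho(t)\|_0\le Ct^{C_1-2M}. \tag{5.2}$$

### 5.3. The derivatives

Fix $j$. Let $Y_1,Y_2$ be the push-forwards of $\partial_1,\partial_2$ by the area-preserving map
$$y\mapsto y\,\exp\Big(i\int_{t_1}^t\Omega_j(y,\tau)\,d\tau\Big).$$
These vector fields have the following properties.

- They equal $\partial_1,\partial_2$ at $t=t_1$.
- They commute with each other and with $\partial_t+\Omega_j\partial_\theta$.
- They satisfy $Y_i\{f,g\}=\{Y_if,g\}+\{f,Y_ig\}$.
- Each $C^l$ norm of their coefficients is bounded by a power of $t$.

In this subsection, $\lesssim$ hides a factor $Ct^{C_2}$. Put
$$\mathsf n=\|\phi\|_{k-s}+t^{-3M}.$$
For $|\alpha|=k$ let $f=Y^\alpha\phi_j$, so that $\|f\|_0\lesssim\|\phi\|_k$. We claim that
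$$\Big|\frac d{dt}\|f\|_0^2\Big|\lesssim \mathsf n\,\|\phi\|_k. \tag{5.3}$$

Near $\bar B_{3/2}$ we write
$$\varphi_j+E_j=\kappa_jK\phi_j+\sigma .$$
Here $K$ has kernel $\chi(y)G(\Phi_j(y)-\Phi_j(y'))\chi(y')$, where $\chi\in C_c^\infty(B_2)$ equals one near $\bar B_{3/2}$. The function $\sigma$ collects $E_j$ and the fields of the other cores. Every $C^l$ norm of $\nabla\sigma$ is at most $C\mathsf n$.

By (F), $K$ is a symmetric pseudodifferential operator of order $-2s$, with bounds uniform in $t$. In particular,
$$\|\nabla(\varphi_j+E_j)\|_{k-1}\le C\mathsf n.$$
We also use the following standard fact [28]. The commutator of $K$ with a differential operator of order $m$ has order $m-1-2s$, and its Sobolev bounds are controlled linearly by finitely many derivatives of the coefficients.

By (2.4) and the Leibniz rule, we must estimate the products in $L^2$ of $f$ with
$$\{Y^\beta(\varphi_j+E_j),\,Y^{\alpha-\beta}(U+\phi_j)\},\qquad\beta\le\alpha .$$

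*The case $\beta=0$.* The term $\{\varphi_j+E_j,f\}$ is orthogonal to $f$. The term containing $U$ has norm $\lesssim\mathsf n$.

*The case $0<|\beta|<k$.* The bracket is a sum of terms $\partial^a(\varphi_j+E_j)\,\partial^b(U+\phi_j)$ with coefficients $\lesssim1$, where
$$1\le|a|\le k,\qquad |b|\le k,\qquad |a|+|b|\le k+2.$$
Since $k\geq5$, one of the two orders is at most $k-2$. Estimating that factor in $L^\infty$ shows that the bracket has norm $\lesssim\mathsf n$.

*The case $\beta=\alpha$.* The contribution of $\sigma$ has norm $\lesssim\mathsf n$. So does the contribution of the commutator, since
$$\|\nabla[Y^\alpha,K]\phi_j\|_0\lesssim\|\phi\|_{k-2s}.$$
We are left with $\int\{Kf,U+\phi_j\}f$. As $W\partial_\theta$ is skew-symmetric and $K$ is symmetric,
$$\Big|\int\{Kf,U\}f\Big|=\frac12\Big|\int f\,[W\partial_\theta,K]f\Big|\le C\|f\|_{H^{-s}}^2\lesssim\|\phi\|_{k-s}^2.$$
Finally, (2.1) in the variable $x=\Phi_j(y)$ gives
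$$\Big|\int\{Kf,\phi_j\}f\Big|\le C\|\phi_j\|_{C^2}\|f\|_0^2\lesssim\mathsf n\,\|\phi\|_k .$$
This proves (5.3).

Interpolating between (5.1) and (5.2), we obtain
$$\mathsf n\le Ct^{-M-(M-C_1)s/k}.$$
We integrate (5.3) from $T_2$, where $f=0$, to $t_1$, where $f=\partial^\alpha\phi_j$. Together with (5.2), this gives
$$\|\phi(t_1)\|_k^2\le C\,t_1^{\,C_3-2M-sM/k}.$$
If $M$ is large in terms of $k$, there is therefore a time $T_{k,M}$ such that
$$\|\phi(t_1)\|_k\le\tfrac12t_1^{-M}\qquad\text{whenever }t_1\ge T_{k,M}. \tag{5.4}$$

### 5.4. Continuation

Take $k=5$ and one admissible $M$. By §5.1, (5.4) and the local theory, a continuity argument shows that the solution exists and satisfies (5.1) on $J\cap[T_0,\infty)$, for a suitable $T_0$.

For any other $k\ge5$ and any large $M$, the same argument gives $\|\phi\|_k\le t^{-M}$ on $J\cap[\max(T_0,T_{k,M}),\infty)$. The remaining times lie in the bounded interval $[T_0,T_{k,M}]$. There (2.2) and the $H^5$ bound control the $H^k$ norm. This proves the proposition for bounded $J$.

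If $J$ is unbounded, let $T_2\to\infty$. The corresponding solutions and their time derivatives are bounded in every $H^k$, and their supports are bounded locally in time. By the Arzelà–Ascoli theorem, a subsequence converges to a smooth solution with the same estimates. ∎

## 6. Conclusion of the proofs

### 6.1. Proof of Theorem 1

Fix $D$ as in Lemmas 3.2 and 3.3. Let $\Theta$ be the pair of Lemma 3.2 at $t=0$, divided by $c_D$. It is smooth and compactly supported, and it travels with velocity $(1,0)$.

By Proposition 3.2 and Lemma 4.2, Proposition 2.1 applies on a half-line. Since $z_\ell=O(t^{1-p})$ and $\Sigma_j-\mathrm{id}=O(t^{-p})$ in every $C^k$,
$$\Big\|\bar\omega(t)-\sum_\ell\Theta_{c_\ell}(\cdot-b_\ell-c_\ell t)\Big\|_{H^k}\le C_kt^{1-p}.$$
The same bound then holds for $\omega$. ∎

### 6.2. Proof of Theorem 2

We look for a solution of $\dot\xi=\mathcal V(\xi)$ of the form $\xi=t^\lambda(a+z(\tau))$, with $\tau=\log t$. By (1.3) and homogeneity, $z$ must solve
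$$z'=Bz+\mathcal E(z,\tau),\qquad B=DV(a)-\lambda .$$
Since $\mathcal V-V\in S^{p+1}$, for small $z$ we have
$$|\mathcal E|\le C(|z|^2+e^{-2\tau/p}),\qquad |D_z\mathcal E|\le C(|z|+e^{-2\tau/p}).$$

Choose $\nu\in(\frac1p+\beta,\frac2p)$ so that no eigenvalue of the real matrix $B$ has real part $-\nu$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for real parts below and above $-\nu$. For large $\tau_0$, the map
$$z\mapsto\int_{\tau_0}^\tau e^{(\tau-\tau')B}\Pi_-\mathcal E\,d\tau'-\int_\tau^\infty e^{(\tau-\tau')B}\Pi_+\mathcal E\,d\tau'$$
is a contraction on the set $\{\sup_{\tau\ge\tau_0}e^{\nu\tau}|z|\le1\}$.

Its fixed point gives a solution with
$$|\xi-t^\lambda a|\le t^{1/p-\nu}\le t^{-\beta},\qquad d(\xi)^p\ge t/A$$
for some $A$. Lemma 4.1 and Proposition 2.1 now apply. Since $\Xi_j-\mathrm{id}=O(1/t)$ in every $C^k$, the theorem follows. ∎

### 6.3. Proof of Theorem 3

Let $\xi^\varepsilon$ solve
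$$\dot\xi^\varepsilon=\varepsilon^{1-p}\mathcal V(\xi^\varepsilon/\varepsilon)=V(\xi^\varepsilon)+O(\varepsilon^2),\qquad\xi^\varepsilon(0)=\xi^0(0).$$
By Gronwall's inequality, $|\xi^\varepsilon-\xi^0|\le C\varepsilon^2$ on $[0,T]$.

The function $\xi(\tau)=\varepsilon^{-1}\xi^\varepsilon(\varepsilon^p\tau-1)$ solves $\dot\xi=\mathcal V(\xi)$ on
$$J=[\varepsilon^{-p},(1+T)\varepsilon^{-p}].$$
There $d(\xi(\tau))^p\ge\tau/A$, with $A$ independent of $\varepsilon$. For small $\varepsilon$, Lemma 4.1 and Proposition 2.1 give a smooth solution $\omega$ on all of $J$. By the scaling invariance of (1.1),
$$\omega_\varepsilon(x,t)=\varepsilon^{-2}\,\omega\big(x/\varepsilon,\;(t+1)/\varepsilon^p\big)$$
is a solution on $[0,T]$. It has the stated form because $\Xi_j-\mathrm{id}=O(\varepsilon^p)$ in every $C^k$. ∎
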